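\documentclass{article}
\title{Random matrix completion and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\edge}{\mathfrak{e}}
\newcommand{\im}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\allowdisplaybreaks

\begin{document}

\maketitle

\begin{abstract}
Fill a Young diagram with iid complex random variables and complete it to a matrix of least operator norm. For Gaussian entries, the square of this norm is distributed as the exponential last passage time across the diagram. We prove that the two laws merge for general entries, uniformly over all large diagrams whose first row and column do not dominate, if and only if the tail of an entry is $o(u^{-4})$. Consequently the one-point law of the KPZ fixed point, for every initial condition, is a universal limit law of iid matrices. The Airy$_{2\to1}$ law found at the edge of symplectic Schur measures is one example and the Baik--Rains law is another. A third is that the distance from a complex iid matrix to the triangular matrices has Tracy--Widom GOE fluctuations.
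\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $Z$ be an infinite array of independent standard complex Gaussians, with top left $k\times m$ corner $Z[k,m]$, and let $(w_{ij})$ be independent exponential variables of mean one. Johansson's identity~\cite{joh1} says that
\begin{equation} \label{eq:johansson}
 \|Z[k,m]\|^2 \overset{d}{=} L(k,m) := \max_{\pi} \sum_{(i,j)\in\pi} w_{ij},
\end{equation}
where $\pi$ runs over the directed lattice paths from $(1,1)$ to $(k,m)$. Both sides make sense for a Young diagram $D$ in place of the rectangle. For an array $X$ we put
\begin{equation} \label{eq:def}
 \|X\|_D := \min\{\|Y\| : Y_{ij}=X_{ij} \text{ for all } (i,j)\in D\}, \qquad L_D := \max_{(k,m)\in D} L(k,m),
\end{equation}
where $Y$ is a complex matrix with as many rows and columns as $D$. The first quantity is the value of the completion problem of Arveson and Parrott~\cite{arv,par}. The second gives the one-point law of the totally asymmetric simple exclusion process (TASEP), with the boundary of $D$ as initial condition.

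We show that $\|X\|_D^2$ and $L_D$ have the same law when $X=Z$, and asymptotically the same law for general iid entries.

\paragraph{Background.} One-point fluctuations in the KPZ class depend on the initial condition. The possible limits are the marginals of the KPZ fixed point of Matetski--Quastel--Remenik~\cite{mqr}. They include the Tracy--Widom GUE law for narrow wedge data, the GOE law for flat data, the Baik--Rains law for stationary data~\cite{br0}, and the Airy$_{2\to1}$ laws for half-flat data~\cite{bfs}. The last of these is tied to symplectic characters. Bisi--Zygouras~\cite{bz1,bz2} used such characters to compute the law of $L_D$ for staircases and trapezoids. Betea~\cite{bet} found the Airy$_{2\to1}$ kernel at the edge of a signed symplectic Schur measure, whose gap probabilities are Toeplitz+Hankel determinants, and he expected it to be universal among measures of that kind.

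The GUE law is known to be universal in a much stronger sense: the fluctuations of the left side of~\eqref{eq:johansson} do not depend on the entry law~\cite{sos,py}. The optimal tail condition for a single matrix is due to Lee--Yin~\cite{ly} in the Wigner case and to Ding--Yang~\cite{dy} in the covariance case. Our aim is to obtain this kind of universality for the Airy$_{2\to1}$ laws and for all the other marginals of the fixed point.

The closest earlier results are as follows. Versions of~\eqref{eq:johansson} for nested Gaussian corners appear in~\cite{bar,fr,bp,dw,avmw}, and Ferrari--Frings~\cite{ff} showed that connections of this type hold along space-like paths. For the staircase, $L_D$ is distributed as the top eigenvalue of the Laguerre orthogonal ensemble, and also as the all-time maximum of the top eigenvalue of a Hermitian Brownian motion with drift~\cite{br1,fw}. For non-Gaussian entries, Sodin~\cite{sod} proved joint edge universality for a fixed number of corners of a Wigner matrix. Decorrelation and almost sure extremes along one nested sequence of corners are studied in~\cite{bcehk,yan}. A general diagram requires the joint law of a growing number of corners, which may be spread over a macroscopic range of aspect ratios.

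\paragraph{Main results.} Throughout, the entries of $X$ are independent copies of a complex variable $\xi$ with
\begin{equation} \label{eq:moments}
 \EE \xi = \EE \xi^2 = 0, \qquad \EE|\xi|^2=1.
\end{equation}
The relevant tail condition is
\begin{equation} \label{eq:tail}
 \lim_{u\to\infty} u^4\, \PP(|\xi|>u)=0.
\end{equation}
Put $\mu(k,m)=(\sqrt k+\sqrt m)^2$ and $\mu(D)=\max_{(k,m)\in D}\mu(k,m)$. We call $D$ \textit{$\varepsilon$-balanced} if its first row and first column have length at most $(1-\varepsilon)\mu(D)$. Some such restriction is needed, since for a single row $\|X\|_D^2$ is a sum of iid variables.

\medskip
\textbf{Theorem A.} Fix $0<\varepsilon\le 1/2$. Condition~\eqref{eq:tail} holds if and only if
\[
 \sup_{r\in\R} \left| \PP(\|X\|_D^2\le r)-\PP(L_D\le r) \right| \longrightarrow 0
\]
as $\mu(D)\to\infty$, uniformly over all $\varepsilon$-balanced diagrams $D$.
\medskip

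This is our main result, proved as Theorem~\ref{thm:main}. No regularity of the boundary of $D$ is assumed, and no limit law need exist. The proof starts from an exact identity.

\medskip
\textbf{Theorem B.} For every Young diagram, $\|Z\|_D^2$ and $L_D$ have the same law.

\medskip
\textbf{Theorem C.} The unit ball of $\|\cdot\|_D$ in $\C^D$ has volume $\pi^{|D|}$ divided by the product of the hook lengths of $D$.
\medskip

These are Theorem~\ref{thm:exact} and Corollary~\ref{cor:hook}. They follow by combining the Arveson--Parrott formula with the known Gaussian transition densities. The passage to general entries takes two further steps. One is an anti-concentration bound for $L_D$ which is uniform in the shape, Proposition~\ref{prop:anti}. The other is the following comparison, stated precisely in Theorem~\ref{thm:compare}.

\medskip
\textbf{Theorem D.} Under~\eqref{eq:tail}, the joint distribution function of the norms of \textit{all} macroscopic corners of an $N\times N$ iid matrix agrees asymptotically with the Gaussian one, up to a shift of the thresholds that is polynomially smaller than the fluctuations.
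\medskip

The only random matrix estimate that we import is eigenvalue rigidity for Gaussian matrices. The resolvent bounds needed for $X$ are produced by the comparison itself.

We then take limits.

\medskip
\textbf{Theorem E.} Assume~\eqref{eq:tail}. If the boundaries of the diagrams $D_N$, rescaled around the line $i+j=N$, converge to a profile $f$, then $(\|X\|_{D_N}^2-2N)/(2N^{1/3})$ converges in law to the value at time $1$ and position $0$ of the KPZ fixed point started from $f$.

\medskip
\textbf{Theorem F.} Assume~\eqref{eq:tail}, and let $d_N$ be the operator norm distance from $X[N,N]$ to the upper triangular matrices. Then
\[
 \PP\left( d_N^2 \le 2N+(2N)^{1/3}s \right) \longrightarrow F_{\mathrm{GOE}}(s).
\]
Trapezoids give the Airy$_{2\to1}$ laws, and a random walk boundary gives the Baik--Rains law.
\medskip

The precise statements are Theorem~\ref{thm:kpz} and Corollary~\ref{cor:examples}.

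\paragraph{Outline.} Section~\ref{sec:prelim} recalls the Arveson--Parrott formula, the RSK correspondence and rigidity. Section~\ref{sec:gauss} treats Gaussian entries: Theorems B and C are in~\ref{sec:exact} and anti-concentration is in~\ref{sec:anti}. In Section~\ref{sec:general} we prove a Lindeberg principle, apply it to resolvents, and deduce Theorems D and A. Theorems E and F are in Section~\ref{sec:asymptotics}, and Section~\ref{sec:conclusion} lists some open problems.

\paragraph{Notations.} We write $\N=\{1,2,\dots\}$. A Young diagram is a finite nonempty subset of $\N^2$ closed under decreasing either coordinate. Its \textit{outer cells} are its maximal elements. For $R=(k,m)$ we abbreviate $X[k,m]$ to $X[R]$. For decreasing nonnegative vectors, $|\lambda|=\sum_i\lambda_i$, and $\nu\prec\lambda$ means $\lambda_1\ge\nu_1\ge\lambda_2\ge\cdots$, with missing entries read as zeros. The constants $C,c>0$ may change from line to line, and $N$ is always taken large enough.

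\section{Completions, RSK and rigidity}
\label{sec:prelim}

\subsection{The Arveson--Parrott formula}

\begin{prop}[\cite{arv,par}] \label{prop:arveson}
For every array $X$ and diagram $D$ we have $\|X\|_D=\max_{R\in D}\|X[R]\|$.
\end{prop}

\begin{proof}
Each $X[R]$ with $R\in D$ is a submatrix of every completion, which gives one inequality. For the other, Parrott's theorem~\cite{par} states that
\[
 \min_{z}\left\|\begin{pmatrix} A& b\\ c& z\end{pmatrix}\right\| = \max\left\{ \left\|\begin{pmatrix} A& b\end{pmatrix}\right\|, \left\|\begin{pmatrix} A\\ c\end{pmatrix}\right\| \right\}.
\]
Add the missing cells one at a time, keeping a Young diagram at each stage. The entry in the new cell $(k,m)$ can be chosen so that the $k\times m$ corner has the larger of the norms of the $(k-1)\times m$ and $k\times(m-1)$ corners. Thus the maximum never increases.
\end{proof}

\subsection{Interlacing along the boundary}

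The \textit{boundary path} $p_t=(k_t,m_t)$, $0\le t\le T$, of $D$ starts at $(k_0,0)$, where $k_0$ is the number of rows, and stops when $k_t=0$. From $(k,m)$ it makes a \textit{column step} to $(k,m+1)$ if that cell lies in $D$, and a \textit{row step} to $(k-1,m)$ otherwise. It visits every outer cell. A column step adds one entire column of $D$ to the current rectangle, and a row step removes one entire row of $D$.

Let $\mathcal C_D$ be the cone of sequences $(\lambda^t)_{0\le t\le T}$, where $\lambda^t$ has $\min(k_t,m_t)$ entries, such that $\lambda^{t-1}\prec\lambda^t$ at column steps and $\lambda^t\prec\lambda^{t-1}$ at row steps. Writing $\lambda^t$ on the diagonal of $D$ that ends at $p_t$ identifies $\mathcal C_D$ with the nonnegative arrays on $D$ that increase weakly along rows and columns.

The RSK correspondence is a piecewise linear, volume preserving bijection $w\mapsto(\lambda^t)$ from $\R_+^D$ to $\mathcal C_D$ such that
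\begin{equation} \label{eq:greene}
 \lambda^t_1=L(p_t), \qquad |\lambda^t|=\sum_{i\le k_t,\ j\le m_t} w_{ij};
\end{equation}
see~\cite{pak,kra,boz} and the summary in~\cite[Section 2.2]{bcgr}. For iid exponential weights its output therefore has density
\begin{equation} \label{eq:density}
 \exp\Big( -\sum_{\text{column steps }t} \big(|\lambda^t|-|\lambda^{t-1}|\big) \Big) \quad\text{on } \mathcal C_D.
\end{equation}

\subsection{Rigidity for Gaussian corners}

For fixed $0<\kappa<1$ put
\[
 \Rec=\Rec_\kappa=\N^2\cap[\kappa N,N]^2, \qquad \edge_R=\sqrt{\mu(R)/N}.
\]

\begin{prop} \label{prop:rigidity}
There is $c=c(\kappa)>0$ such that the following holds for every fixed $\gamma>0$, with probability at least $1-N^{-10}$. For all $R\in\Rec$, the singular values $s_1\ge s_2\ge\cdots$ of $Z[R]/\sqrt N$ satisfy
\[
 |s_1-\edge_R|\le N^{-2/3+\gamma}, \qquad s_a\le \edge_R+N^{-2/3+\gamma}-c(a/N)^{2/3} \quad\text{for all }a.
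\]
\end{prop}

\begin{proof}
By~\cite[Theorem 2.10]{bekyy}, the upper half of the squared singular values lie within $N^{-2/3+\gamma/2}$ of the Marchenko--Pastur quantiles, outside an event of probability smaller than any power of $N$. The Marchenko--Pastur mass within distance $u$ of the upper edge is $O(u^{3/2})$, and the first quantile is within $O(N^{-2/3})$ of that edge. This gives the bounds for the upper half. The remaining bounds follow by monotonicity after decreasing $c$. Finally take a union bound over $R$.
\end{proof}

\section{Gaussian entries}
\label{sec:gauss}

\subsection{The exact law}
\label{sec:exact}

\begin{thm} \label{thm:exact}
For every $D$, the squared singular values of the matrices $Z[p_t]$, $0\le t\le T$, have joint density~\eqref{eq:density}. In particular $\|Z\|_D^2\overset{d}{=}L_D$.
\end{thm}

\begin{proof}
The one-step computations are standard~\cite{bar,fr,dw}; we recall them and check that they can be chained. For a vector $\nu$ with $n\le k$ entries put
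\[
 v_k(\nu)=\prod_{i<j}(\nu_i-\nu_j)\prod_i\nu_i^{k-n}.
\]
The squared singular values of $Z[k,m]$ have the Wishart density, which is proportional to $v_k(\lambda)v_m(\lambda)e^{-|\lambda|}$.

Consider a column step from $(k,m)$, with spectrum $\nu$, to $(k,m+1)$, with spectrum $\lambda$. The new column is independent of all earlier blocks. Expanding it in an eigenbasis of $Z[k,m]Z[k,m]^*$ shows that the $\lambda_i$ are the roots of
\[
 1=\frac{u_0}{z}+\sum_{i}\frac{u_i}{z-\nu_i}.
\]
Here the $u_i$ are independent of each other and of the past. They are standard exponentials for $i\ge1$. The term $u_0$ is absent if $m\ge k$, and otherwise it has the Gamma law of shape $k-m$. The map $u\mapsto\lambda$ is a bijection onto the vectors strictly interlacing with the poles. Comparing residues gives $\sum u_i=|\lambda|-|\nu|$ and $u_0=\prod\lambda_i/\prod\nu_i$. By the Cauchy determinant, $|\partial u/\partial\lambda|$ is the Vandermonde product of $\lambda$ divided by that of the poles. In both cases the density of $\lambda$ given the past is therefore a constant times
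\begin{equation} \label{eq:column}
 \frac{v_k(\lambda)}{v_k(\nu)}\, e^{-(|\lambda|-|\nu|)}\, \mathbf 1_{\nu\prec\lambda}.
\end{equation}

Now consider a row step from $(k,m)$, with spectrum $\lambda$, to $(k-1,m)$, with spectrum $\nu$. All blocks seen so far have at least $k$ rows. Multiplying the first $k$ rows of $Z$ by an independent Haar unitary changes neither their spectra nor the law of $Z$. Hence the law of $\nu$ given the past depends only on $\lambda$. By the Wishart density for $\nu$ and the transpose of~\eqref{eq:column}, the pair $(\nu,\lambda)$ has density proportional to $v_{k-1}(\nu)v_m(\lambda)e^{-|\lambda|}\mathbf 1_{\nu\prec\lambda}$. So the density of $\nu$ given the past is a constant times
\begin{equation} \label{eq:row}
 \frac{v_{k-1}(\nu)}{v_k(\lambda)}\, \mathbf 1_{\nu\prec\lambda}.
\end{equation}

In the product of~\eqref{eq:column} and~\eqref{eq:row} along the path, the factors $v$ telescope and leave~\eqref{eq:density}. The last assertion follows from Proposition~\ref{prop:arveson} and~\eqref{eq:greene}.
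\end{proof}

\begin{rem} \label{rem:growth}
The law of a random diagram is determined by the probabilities that it contains given diagrams. So, for each fixed $r$, the set $\{R:\|Z[R]\|^2\le r\}$ has the law of the corner growth model at time $r$.
\end{rem}

\begin{rem}
The row and column sums of $(|Z_{ij}|^2)$ over $D$ are differences of the $|\lambda^t|$, exactly as for $w$ in~\eqref{eq:greene}. By a change of measure, $\|Z\|_D^2\overset{d}{=}L_D$ remains true when $\EE|Z_{ij}|^2=\EE w_{ij}=1/(a_i+b_j)$ with $a_i,b_j>0$. The symplectic character integrals of~\cite{bz1} for staircases and trapezoids are thus Gaussian measures of balls for $\|\cdot\|_D$.
\end{rem}

\begin{cor} \label{cor:hook}
If $h(c)$ is the hook length of the cell $c$, then
\[
 \mathrm{Vol}\{X\in\C^D:\|X\|_D\le1\}=\prod_{c\in D}\frac{\pi}{h(c)}.
\]
\end{cor}

\begin{proof}
The Gaussian density on $\C^D$ equals $\pi^{-|D|}$ times~\eqref{eq:density}, evaluated at the spectra. Hence the spectra push Lebesgue measure forward to $\pi^{|D|}$ times Lebesgue measure on $\mathcal C_D$. The unit ball corresponds to arrays with entries at most $1$. These form one simplex of volume $1/|D|!$ for each standard tableau of shape $D$, and the hook length formula counts the tableaux.
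\end{proof}

For rectangles this is Hua's formula for the volume of the matrix ball.

\subsection{Anti-concentration for arbitrary shapes}
\label{sec:anti}

We now show that $L_D$ cannot concentrate on a scale polynomially smaller than $N^{1/3}$. A union bound over outer cells would lose a power of $N$. Instead we resample the top line in one window at a time, in the spirit of Corwin--Hammond~\cite{ch}, and compare with events of bounded overlap.

\begin{prop} \label{prop:anti}
Fix $\kappa$ and $0<\gamma<1/6$. For large $N$, every $D$ with outer cells in $\Rec_\kappa$, and all $r\in\R$ and $d>0$,
\[
 \PP(r<L_D\le r+d)\le 30\, d\, N^{-1/3+2\gamma}+N^{-10}.
\]
\end{prop}

\begin{proof}
Put $g_t=\lambda_1^t$, $n=\lceil N^{2/3}\rceil$ and $\vartheta=N^{-1/3+2\gamma}$. We may assume $d\vartheta\le1/2$. Consider the windows
\[
 I_j=[jn,(j+1)n]\ \subset\ J_j=((j-1)n,(j+2)n),
\]
for those $j$ such that $p_t$ is an outer cell for some $t\in I_j$. On the closure of such a $J_j$ the path stays in $\Rec_{\kappa/2}$. For $S\subset\R$ let
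\[
 \mathcal E_j(S)=\Big\{\max_{t\in I_j}g_t\in S, \text{ and } g_t\le r+d \text{ for all } t\notin J_j\Big\}.
\]
Let $\Omega_j$ be the event that $|g_t-\mu(p_t)|\le5N^{1/3+\gamma}$ at the four endpoints of $I_j$ and $J_j$. By Theorem~\ref{thm:exact} and Proposition~\ref{prop:rigidity}, all the $\Omega_j$ hold together with probability at least $1-N^{-10}$. We claim that
\begin{equation} \label{eq:shift}
 \PP\big(\mathcal E_j((r,r+d])\cap\Omega_j\big)\le e^2\, \PP\big(\mathcal E_j((r+v,r+v+d])\big), \qquad 0\le v\le1/\vartheta.
\end{equation}
Averaging this over $v=d,2d,\dots,\lfloor1/(d\vartheta)\rfloor d$ bounds the left side by $2e^2d\vartheta\,\PP(\mathcal E_j((r+d,\infty)))$. The events $\mathcal E_j((r+d,\infty))$ are disjoint for indices that differ by at least two, so their probabilities sum to at most $2$. Since $r<L_D\le r+d$ implies $\mathcal E_j((r,r+d])$ for some $j$, and $4e^2<30$, the proposition follows from the claim.

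To prove~\eqref{eq:shift}, call the four endpoints $t_0<t_1<t_2<t_3$. Condition on all $\lambda_i^t$ with $i\ge2$, and on $g_t$ for $t\notin J_j$. By~\eqref{eq:density}, the process $(g_t)_{t_0\le t\le t_3}$ is then a random walk conditioned on its endpoints and on staying above a floor, which is determined by the $\lambda_2^t$. Its steps are independent. They go up by an exponential of rate $1-\rho$ at column steps, and down by an exponential of rate $\rho$ at row steps. Every $\rho\in(0,1)$ gives the same conditional law, because the total displacement is fixed. We take $\rho=\sqrt k/(\sqrt k+\sqrt m)$, where $(k,m)=p_{t_1}$, so that
\begin{equation} \label{eq:gradient}
 \partial_m\mu(p_{t_1})=\frac1{1-\rho}, \qquad \partial_k\mu(p_{t_1})=\frac1\rho.
\end{equation}

Integrate out the values on $(t_0,t_1)$ and $(t_2,t_3)$. The conditional density of $g=(g_t)_{t\in I_j}$ is proportional to
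\[
 q_1(g_{t_1}-g_{t_0})\, q_2(g_{t_3}-g_{t_2})\, W(g).
\]
Here $q_1$ and $q_2$ are the densities of the sums of the steps on the two side intervals. The factor $W$ is the product of the step densities within $I_j$, the indicator that $g$ is above the floor, and the probabilities that the two side bridges stay above the floor. Efron's theorem~\cite{efr} says that, for independent variables with log-concave densities, the conditional expectation of an increasing function given their sum increases with the sum. Apply it to the left bridge and to the time reversal of the right bridge. It shows that raising $g$ by a constant cannot decrease $W$, as long as $q_1$ and $q_2$ stay positive.

Let $q$ be $q_1$ or $q_2$, and let $\bar x$ be its mean. The density proportional to $e^{\pm\vartheta x}q(x)$ is obtained by replacing $\rho$ with $\rho\pm\vartheta$. It is log-concave, its variance is $O(n)$, and its mean is shifted from $\bar x$ by at least $n\vartheta$ in the direction of the tilt. The mode of a unimodal density is within $\sqrt3$ standard deviations of its mean, and $n\vartheta\gg\sqrt n$. Therefore $e^{\vartheta x}q(x)$ increases and $e^{-\vartheta x}q(x)$ decreases on $|x-\bar x|\le n\vartheta/2$. In other words, $\log q$ is finite and $\vartheta$-Lipschitz on that interval.

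On $\Omega_j$, by~\eqref{eq:gradient} and Taylor's formula, the argument of $q$ differs from $\bar x$ by $O(N^{1/3+\gamma}+n^2/N)=o(n\vartheta)$. Also $1/\vartheta=o(n\vartheta)$. Hence raising $g$ by $v\le1/\vartheta$ multiplies its density by at least $e^{-2}$. This proves~\eqref{eq:shift}.
\end{proof}

\section{General entries}
\label{sec:general}

Our comparison draws on several known devices: the smoothed maximum of~\cite{cha,cck}, smooth cutoffs as in~\cite{tv}, the resolvent comparison of~\cite{eyy}, and the interpolation and isotropic summation of~\cite{ky}. We put the a priori bounds and the event of interest into one smoothed maximum. All derivative estimates then become deterministic, and the number of corners costs only a logarithm.

\subsection{A Lindeberg principle}

For a function on $\C^{N\times N}$, we write $\partial_{ij}^r$ for any partial derivative of order $r$ in the real and imaginary parts of the entry $(i,j)$. In a sum over $i,j$, the same type of derivative is used in every term. Let $\mathbf E_{ij}$ be the matrix units.

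Let $(Q_\alpha)$ be a family of at most $N^{C}$ smooth real functions on $\C^{N\times N}$, and put $M=\max_\alpha|Q_\alpha|$. We call the family \textit{stable} if, for every matrix $B$ with $M(B)\le2$ and every $\alpha$, there are weights $w_{\alpha,ij}\in[0,1]$, which may depend on $B$, such that
\begin{align}
 |\partial_{ij}^rQ_\alpha(B+\zeta\mathbf E_{ij})|&\le Cw_{\alpha,ij} \qquad (1\le r\le4,\ |\zeta|\le c), \tag{S1}\\
 \sum_{i,j}w_{\alpha,ij}^2&\le CN^{3/2-c}, \tag{S2}\\
 \Big|\sum_{i,j}\partial_{ij}^3Q_\alpha(B)\Big|&\le CN^{3/2-c}. \tag{S3}
\end{align}
The constants must not depend on $N$, $B$ or $\alpha$.

\begin{prop} \label{prop:lindeberg}
Let $\sqrt N A$ and $\sqrt N A'$ be $N\times N$ iid matrices whose entry laws $\xi,\xi'$ satisfy~\eqref{eq:moments} and~\eqref{eq:tail}. For a stable family,
\[
 \PP(M(A)\le1/2)\le\PP(M(A')\le1)+o(1).
\]
The error depends only on $N$, the two laws and the constants above.
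\end{prop}

\begin{proof}
By~\eqref{eq:tail} we can choose $\omega=\omega_N\to0$, with $\omega\ge1/\log N$, such that all entries of $A$ and $A'$ have modulus at most $\omega$ with probability $1-o(1)$. We may thus replace their entry laws by those of
\[
 a=N^{-1/2}\xi\,\mathbf 1_{|\xi|\le\omega\sqrt N}, \qquad a'=N^{-1/2}\xi'\,\mathbf 1_{|\xi'|\le\omega\sqrt N}.
\]
Integrating the bound $\PP(|\xi|>u)\le Cu^{-4}$ gives
\begin{equation} \label{eq:truncated}
 \EE|a|^r\le CN^{-r/2}\quad(r\le3), \qquad \EE|a|^4\le CN^{-2}\log N,
\end{equation}
and likewise for $a'$. Together with~\eqref{eq:moments}, it also shows that the joint moments of orders one and two of the real and imaginary parts differ between $a$ and $a'$ by $O(N^{-2}\log^3N)$.

Add the functions $-Q_\alpha$ to the family. With $\beta$ a large constant multiple of $\log N$, put
\[
 \pi_\alpha=e^{\beta(Q_\alpha-3/4)}, \qquad V=\sum_\alpha\pi_\alpha, \qquad \Phi=\chi(V).
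\]
Here $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $M\le1/2$ implies $V\le1$, and $V\le2$ implies $M\le1$. So it suffices to prove $\EE\Phi(A)-\EE\Phi(A')\to0$.

Let $B$ have entries of modulus at most $\omega$, and let $B^{ij}$ be $B$ with the entry $(i,j)$ set to zero. Define
\[
 S_{ij}(B)=\sup\big\{|\partial_{ij}^r\Phi(B^{ij}+\zeta\mathbf E_{ij})| : 1\le r\le4,\ |\zeta|\le\omega\big\}.
\]
We claim the deterministic bounds
\begin{equation} \label{eq:deterministic}
 \sum_{i,j}S_{ij}(B)\le N^{7/4+o(1)}, \qquad \Big|\sum_{i,j}\partial_{ij}^3\Phi(B)\Big|\le N^{3/2-c+o(1)}.
\end{equation}

For the first, we may suppose that some $S_{ij}(B)$ is nonzero. Then $V(B')\le2$ for a matrix $B'$ that differs from $B$ in one entry, by at most $2\omega$. Condition (S1) at $B'$ gives $|Q_\alpha(B)-Q_\alpha(B')|\le C\omega$ for every $\alpha$. Hence $M(B)\le2$ and $V(B)\le2e^{C\omega\beta}=N^{o(1)}$. We can now use the weights at $B$ for all entries. The derivatives of $\Phi$ vanish where $V>2$, so the chain rule and (S1) give
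\[
 S_{ij}(B)\le C\beta^4e^{C\omega\beta}\sum_\alpha\pi_\alpha(B)\,w_{\alpha,ij} \qquad\text{for all }i,j.
\]
By (S2) and Cauchy--Schwarz, $\sum_{i,j}w_{\alpha,ij}\le CN^{7/4}$. This proves the first bound.

For the second, we may suppose $V(B)\le2$. The chain rule and Cauchy--Schwarz give, at $B$,
\[
 \partial_{ij}^3\Phi=\beta\chi'(V)\sum_\alpha\pi_\alpha\,\partial_{ij}^3Q_\alpha+O\Big(\beta^3\sum_\alpha\pi_\alpha w_{\alpha,ij}^2\Big).
\]
Summing over $i,j$ and using (S2) and (S3) completes the proof of~\eqref{eq:deterministic}.

For $0\le\tau\le1$, let $A_\tau$ have independent entries, each distributed as $a'$ with probability $\tau$ and as $a$ otherwise. With $a,a'$ independent of $A_\tau$,
\[
 \frac{d}{d\tau}\EE\Phi(A_\tau)=\sum_{i,j}\EE\big[\Phi(A_\tau^{ij}+a'\mathbf E_{ij})-\Phi(A_\tau^{ij}+a\mathbf E_{ij})\big].
\]
Expand each term to third order. The first and second orders and the remainder contribute $O(N^{-2}\log^3N)\,\EE S_{ij}(A_\tau)$. The third order terms are multiples of $\EE\partial_{ij}^3\Phi(A_\tau^{ij})$, with coefficients of size $O(N^{-3/2})$ that do not depend on $(i,j)$. Replacing $A_\tau^{ij}$ by $A_\tau$ in these terms costs $O(N^{-2})\,\EE S_{ij}(A_\tau)$, because $S_{ij}(A_\tau)$ is independent of the entry $(i,j)$. By~\eqref{eq:deterministic},
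\[
 \Big|\frac{d}{d\tau}\EE\Phi(A_\tau)\Big|\le N^{-1/4+o(1)}+N^{-c+o(1)}. \qedhere
\]
\end{proof}

\subsection{Resolvents of the corners}

Fix $\kappa$ and set
\begin{equation} \label{eq:scales}
 \delta=\tfrac1{100},\quad \ell=N^{-2/3-\delta},\quad \eta=N^{-2/3-4\delta},\quad \Psi=N^{-1/3+6\delta},\quad \Lambda=\Psi/\eta=N^{1/3+10\delta}.
\end{equation}
For $B\in\C^{N\times N}$ and $R=(k,m)\in\Rec$, let
\[
 H=\begin{pmatrix}0&B[R]\\B[R]^*&0\end{pmatrix}, \qquad G=G(z)=(H-z)^{-1}.
\]
The top eigenvalue of $H$ is $\|B[R]\|$. Its indices form two \textit{sides}, $\{1,\dots,k\}$ and $\{\bar1,\dots,\bar m\}$. Let $\mathcal U$ consist of the standard basis vectors and the two unit vectors $\mathbf 1_I/\sqrt{|I|}$, where $I$ is a side. We write $G_{uv}=u^*Gv$, identify indices with basis vectors, and let $\langle G\rangle_I$ be the average of $G_{aa}$ over $a\in I$. We use the spectral parameters
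\begin{equation} \label{eq:grid}
 z=E+\im y, \qquad y\in\{\eta,\ell\}, \qquad E\in\eta\Z\cap[\edge_R-2N^{-2/3+\delta},\,N].
\end{equation}

For a constant $K$ chosen below, the \textit{controls} are the following functions of $B$:
\begin{equation} \label{eq:controls}
 \frac{\Real G_{uv}}K, \qquad \frac{\Imag G_{uv}}K, \qquad \frac{\Imag G_{uu}}\Psi, \qquad N^{-3/4}P_I, \quad\text{where } P_I=\sum_{a\in I}|G_{aa}-\langle G\rangle_I|^2.
\end{equation}
They are taken over all $R\in\Rec$, all $z$ in~\eqref{eq:grid}, all $u,v\in\mathcal U$ and both sides $I$. Let $M_0$ be the largest of their absolute values. The \textit{detectors} are the functions
\[
 \mathcal N_R(E)=\eta\Imag\tr G(E+\im\eta)=\sum_{\lambda}\frac{\eta^2}{(E-\lambda)^2+\eta^2},
\]
where $\lambda$ runs over the eigenvalues of $H$ and $E$ is as in~\eqref{eq:grid}. There are polynomially many controls and detectors.

\begin{prop} \label{prop:gausscontrol}
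There is $K=K(\kappa)$ such that $M_0(Z[N,N]/\sqrt N)\le1/2$ with probability $1-o(1)$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:rigidity} with $\gamma=\delta$. It gives $E-s_a\ge c(a/N)^{2/3}$ for $a\ge CN^{3\delta/2}$. The eigenvalues of $H$ other than the $s_a$ are nonpositive, while $E\ge c$. Therefore
\[
 \sum_\lambda\frac1{|\lambda-z|}\le CN, \qquad \|G\|_{HS}^2=\sum_\lambda\frac1{|\lambda-z|^2}\le\frac{CN^{3\delta/2}}{y^2}.
\]
As $N\eta\Psi=N^{2\delta}$, we obtain $|\langle G\rangle_I|\le C$ and $0\le\Imag\langle G\rangle_I\le CN^{-\delta/2}\Psi$.

The law of $H$ is invariant under conjugation by independent Haar unitaries on the two sides. Use the usual concentration of quadratic and bilinear forms in uniform unit vectors, which follows from the Hanson--Wright inequality and polarization. For $u$ supported on the side $I$, it gives
\[
 |G_{uv}-(u^*v)\langle G\rangle_I|\le N^{\delta/2-1}\|G\|_{HS}
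\]
outside an event of probability smaller than any power of $N$. The right side is $o(\Psi)$. After a union bound, we have $|G_{uv}|\le C$, $\Imag G_{uu}=o(\Psi)$ and $P_I\le N\Psi^2=o(N^{3/4})$ throughout.
\end{proof}

\begin{prop} \label{prop:stable}
At every $B$ with $M_0(B)\le4$, every control and every detector admits weights satisfying \textup{(S1)--(S3)}, with constants depending only on $\kappa$.
\end{prop}

\begin{proof}
Fix $R=(k,m)$ and $z$. Only entries with $i\le k$ and $j\le m$ matter, and the others get weight zero. For $u,v\in\mathcal U$, the hypothesis and the Ward identity give
\begin{equation} \label{eq:ward}
 |G_{uv}|\le C, \qquad \|Gu\|^2=\|G^*u\|^2=\frac{\Imag G_{uu}}y\le\frac{4\Psi}y\le4\Lambda.
\end{equation}
Put $\gamma_u(a)=|G_{ua}|+|G_{au}|$. For a given entry $(i,j)$, put $g_u=\gamma_u(i)+\gamma_u(\bar j)$. These numbers are bounded, and
\begin{equation} \label{eq:sums}
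 \sum_a\gamma_u(a)^2\le C\Lambda,\quad \sum_a\gamma_u(a)\le C\sqrt{N\Lambda},\quad \sum_{i,j}g_u^2\le CN\Lambda,\quad \sum_ag_a^2\le C\Lambda.
\end{equation}

\textit{Conditions \textup{(S1)} and \textup{(S2)}.} Let $J$ be the matrix whose two columns are the basis vectors $i$ and $\bar j$. The resolvent at $B+\zeta\mathbf E_{ij}$ is
\[
 G^\zeta=G-GJ\Theta J^*G, \qquad \Theta=W(1+J^*GJW)^{-1}, \qquad W=\begin{pmatrix}0&\zeta\\\bar\zeta&0\end{pmatrix}.
\]
Since $J^*GJ$ is bounded, $\Theta$ and its first four derivatives are bounded for $|\zeta|\le c$. In particular $|G^\zeta_{uv}|\le C$. By~\eqref{eq:ward}, the vector $G^\zeta u$ has norm at most $C\sqrt{\Psi/y}$, and its derivatives have norm at most $Cg_u\sqrt{\Psi/y}$. Using $\Imag G_{uu}^\zeta=y\|G^\zeta u\|^2$, we find for $1\le r\le4$ that
\begin{equation} \label{eq:derivatives}
 |\partial_{ij}^rG_{uv}^\zeta|\le Cg_ug_v, \qquad |\partial_{ij}^r\Imag G_{uu}^\zeta|\le C\Psi g_u, \qquad \sum_a|\partial_{ij}^rG_{aa}^\zeta|\le C\Lambda.
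\end{equation}
So the first three kinds of control satisfy (S1) with weight $\min(1,g_u)$. The detectors satisfy it with weight $\eta\Lambda=\Psi$. For the last control, write
\begin{equation} \label{eq:variance}
 P_I=\sum_{a\in I}|G_{aa}|^2-\frac{|\Sigma|^2}{|I|}, \qquad \Sigma=\sum_{a\in I}G_{aa}.
\end{equation}
By~\eqref{eq:derivatives}, the derivatives of $P_I$ are $O(\Lambda+\Lambda^2/N)=O(\Lambda)$. Since $N^{-3/4}\Lambda\le\Psi$, the weight $\Psi$ works again. In every case the sum of the squared weights is at most
\[
 C(N\Lambda+N^2\Psi^2)\le CN^{4/3+12\delta}.
\]

\textit{Condition \textup{(S3)}.} Put $\Upsilon=N^{3/4}\Lambda=N^{13/12+10\delta}$. It dominates each of $N$, $N^{1/2}\Lambda^{3/2}$ and $\Lambda^2$. We first show that
\begin{equation} \label{eq:third}
 \Big|\sum_{i,j}\partial_{ij}^3G_{uv}\Big|\le C\Upsilon, \qquad u,v\in\mathcal U.
\end{equation}
The derivative is a linear combination, with coefficients independent of $(i,j)$, of products
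\[
 G_{ua}G_{a'b}G_{b'c}G_{c'v},
\]
where $a,b,c\in\{i,\bar j\}$ and a prime exchanges $i$ and $\bar j$. If one of the two middle factors is off-diagonal, the product is at most $C\gamma_i(\bar j)(g_u^2+g_v^2)$ in modulus. By~\eqref{eq:sums}, these bounds sum to $O(\Lambda\sqrt{N\Lambda})=O(\Upsilon)$.

The remaining products are $G_{ui}G_{\bar j\bar j}G_{ii}G_{\bar jv}$ and the one with $i$ and $\bar j$ exchanged. Their sums over $i,j$ factor into one sum over each side. With $e=\mathbf 1_I/\sqrt{|I|}\in\mathcal U$, we have
\[
 \Big|\sum_{a\in I}G_{ua}G_{aa}\Big|\le\sqrt{|I|}\,|\langle G\rangle_I|\,|G_{ue}|+\|G^*u\|\,P_I^{1/2}\le C\big(N^{1/2}+\Lambda^{1/2}N^{3/8}\big)\le C\Upsilon^{1/2}.
\]
The same bound holds for $\sum_{a\in I}G_{aa}G_{av}$. This proves~\eqref{eq:third}.

The sum in (S3) is consequently $O(\Upsilon/\Psi)=O(N^{17/12+4\delta})$ for the first three kinds of control. For the detectors it is $O(N\eta\Upsilon)=O(N^{17/12+6\delta})$.

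For $P_I$ we apply to~\eqref{eq:variance} the rule $\partial^3|f|^2=2\Real(\bar f\partial^3f)+O(|\partial f|\,|\partial^2f|)$, where the error involves all first and second derivatives. When $f=G_{aa}$, we have $|\partial_{ij}f|\le C\gamma_a(i)\gamma_a(\bar j)$ and $|\partial^2_{ij}f|\le Cg_a^2$. The errors then sum over $i,j$ to at most
\[
 C\sum_b\gamma_a(b)^2\sum_b\gamma_a(b)\le C\Upsilon.
\]
Together with~\eqref{eq:third}, this shows that the first term of~\eqref{eq:variance} contributes $O(N\Upsilon)$. When $f=\Sigma$, we use $|\Sigma|\le CN$, \eqref{eq:derivatives} and~\eqref{eq:third}. The second term then contributes $O(N\Upsilon+N\Lambda^2)=O(N\Upsilon)$. So for the control $N^{-3/4}P_I$, the sum in (S3) is $O(N^{4/3+10\delta})$.

All the exponents obtained for (S2) and (S3) are smaller than $3/2-1/50$.
\end{proof}

\subsection{Comparison and universality}

\begin{thm} \label{thm:compare}
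Assume~\eqref{eq:moments} and~\eqref{eq:tail}, fix $\kappa$, and let $\ell=N^{-2/3-1/100}$. Let $A,A'$ be the matrices $X[N,N]/\sqrt N$ and $Z[N,N]/\sqrt N$, in either order. Uniformly over all thresholds $r_R\in\R\cup\{+\infty\}$,
\[
 \PP\big(\|A[R]\|\le r_R\text{ for all }R\in\Rec\big)\le\PP\big(\|A'[R]\|\le r_R+2\ell\text{ for all }R\in\Rec\big)+o(1).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:stable}, the controls form a stable family. Propositions~\ref{prop:lindeberg} and~\ref{prop:gausscontrol} then show that $M_0\le1$ with probability $1-o(1)$ for both matrices.

Suppose first that $r_R\ge\edge_R-2N^{-2/3+\delta}$ for all $R$. Form a new family from the controls multiplied by $1/2$, together with the functions $2\mathcal N_R(E)$ for $E\ge r_R+\ell$. Let $M$ be its maximal absolute value. Since $M\le2$ implies $M_0\le4$, this family is stable, with constants independent of the thresholds.

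Assume that $M_0(A)\le1$ and that $\|A[R]\|\le r_R$ for all $R$. For the chosen detectors, every eigenvalue satisfies $E-\lambda\ge\ell$. Hence
\[
 \mathcal N_R(E)\le\sum_\lambda\frac{2\eta^2}{(E-\lambda)^2+\ell^2}=\frac{2\eta^2}\ell\Imag\tr G(E+\im\ell)\le\frac{4N\Psi\eta^2}\ell=4N^{-\delta},
\]
and so $M(A)\le1/2$.

Assume next that $M(A')\le1$. An eigenvalue in $[r_R+2\ell,N]$ would lie at distance less than $\eta$ from one of the chosen $E$, and would force $\mathcal N_R(E)>1/2$. So there is no such eigenvalue. Moreover $\PP(\|A'\|>N)\le N^{-2}\EE\|A'\|_{HS}^2=1/N$. The desired inequality now follows from Proposition~\ref{prop:lindeberg}.

Finally, suppose $r_R<\edge_R-2N^{-2/3+\delta}$ for some $R$. Then the left side is at most $\PP(\|A[R]\|\le\edge_R-2N^{-2/3+\delta})$. For Gaussian $A$ this is $o(1)$ by Proposition~\ref{prop:rigidity}. For the other matrix it is $o(1)$ by the same proposition and the case just proved, applied with one finite threshold.
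\end{proof}

\begin{thm} \label{thm:main}
Assume~\eqref{eq:moments} and fix $0<\varepsilon\le1/2$. Then~\eqref{eq:tail} is equivalent to
\begin{equation} \label{eq:main}
 \lim_{n\to\infty}\ \sup_{\substack{D\ \varepsilon\text{-balanced}\\ \mu(D)\ge n}}\ \sup_{r\in\R}\ \left|\PP(\|X\|_D^2\le r)-\PP(L_D\le r)\right|=0.
\end{equation}
\end{thm}

\begin{proof}
Assume~\eqref{eq:tail}. Put $N=\lceil\mu(D)\rceil$ and $\kappa=\varepsilon^2/16$. All errors below are uniform in $D$. By Theorem~\ref{thm:compare} and Proposition~\ref{prop:rigidity}, for each $R\in\Rec$ we have $\|X[R]\|/\sqrt N-\edge_R\to0$ in probability, uniformly in $R$.

We first discard the thin corners. Every cell of $D$ outside $\Rec$ lies in the rectangle with outer cell $(\lceil\kappa N\rceil,\lfloor(1-\varepsilon)N\rfloor)$ or in its transpose. These two outer cells belong to $\Rec$, and for them
\[
 \edge_R\le\sqrt\kappa+\sqrt{1-\varepsilon}+o(1)\le1-\varepsilon/4+o(1).
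\]
A cell attaining $\mu(D)$ has $\edge_R=1-o(1)$, so it lies in $\Rec$. Let $D'$ be the smallest diagram containing $D\cap\Rec$. Its outer cells lie in $\Rec$. By Proposition~\ref{prop:arveson}, $\|X\|_D=\|X\|_{D'}$ with probability $1-o(1)$, and the same holds for $Z$. In view of Theorem~\ref{thm:exact}, it is enough to compare the two laws for $D'$.

By rigidity, $L_{D'}/N\to1$ in probability. By monotonicity we may therefore restrict to $N/2\le r\le2N$. Apply Theorem~\ref{thm:compare} in both directions, with a common threshold on $D\cap\Rec$ and infinite thresholds elsewhere. With $d=6N\ell=6N^{1/3-\delta}$, it gives
\[
 \PP(L_{D'}\le r-d)-o(1)\le\PP(\|X\|_{D'}^2\le r)\le\PP(L_{D'}\le r+d)+o(1).
\]
By Proposition~\ref{prop:anti} with $\gamma=\delta/4$, the two outer probabilities differ by $O(N^{-\delta/2})$. This proves~\eqref{eq:main}.

The converse is the usual large entry argument~\cite{ly}. If~\eqref{eq:tail} fails, then $n^2\,\PP(|\xi|>3\sqrt n)\ge c$ for infinitely many $n$. The $n\times n$ square is $\varepsilon$-balanced, and for those $n$ we have $\PP(\|X[n,n]\|^2>9n)\ge1-e^{-c}$. Since $L(n,n)/n\to4$ in probability, \eqref{eq:main} fails.
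\end{proof}

\section{Asymptotics of completion norms}
\label{sec:asymptotics}

A \textit{height function} is a map $h:\Z\to\Z$ with increments $\pm1$ and with $h(0)$ even. We extend it to $\R$ by linear interpolation. It defines the shape
\[
 D(h)=\{(i,j)\in\N^2:i+j\le h(i-j)\}.
\]
In TASEP, each local maximum of the height function drops by $2$ at rate one. Let $h^t$ be the height at time $t$, started from $h$. Associate the cell $(i,j)\in D(h)$ with the drop at site $i-j$ from height $i+j$. This drop occurs an exponential time after those of the cells $(i+1,j)$ and $(i,j+1)$ which lie in $D(h)$. For finite nonempty $D(h)$ we get the standard relation
\begin{equation} \label{eq:tasep}
 \PP(L_{D(h)}\le t)=\PP(h^t(0)\le0).
\end{equation}

Following~\cite{mqr}, let $\mathrm{UC}$ be the space of upper semicontinuous functions $f:\R\to[-\infty,\infty)$, not identically $-\infty$, with $f(x)\le C(1+|x|)$ for some $C$. Convergence in $\mathrm{UC}$ means local Hausdorff convergence of hypographs, with a common constant $C$. Write $\mathfrak h(t,x;f)$ for the KPZ fixed point started from $f$. By~\cite[Theorem 4.18 and Remark 4.19]{mqr},
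\begin{equation} \label{eq:variational}
 \mathfrak h(1,0;f)\overset{d}{=}\sup_{x\in\R}\big(\mathcal A_2(x)-x^2+f(x)\big),
\end{equation}
where $\mathcal A_2$ is the Airy$_2$ process.

\begin{thm} \label{thm:kpz}
Assume~\eqref{eq:moments} and~\eqref{eq:tail}. Let $h_N$ be height functions such that
\[
 f_N(x):=N^{-1/3}\big(h_N(2N^{2/3}x)-N\big)\longrightarrow f(x)\quad\text{in }\mathrm{UC}.
\]
Then
\[
 \frac{\|X\|_{D(h_N)}^2-2N}{2N^{1/3}}\overset{d}{\longrightarrow}\mathfrak h(1,0;f).
\]
\end{thm}

\begin{proof}
The common growth bound shows that every cell of $D(h_N)$ satisfies
\[
 i+j\le N+CN^{1/3}+CN^{-1/3}|i-j|,
\]
and hence $i+j\le N+o(N)$. Since $f$ is finite somewhere, there is a cell with both coordinates equal to $N/2+o(N)$. Thus $\mu(D(h_N))=2N+o(N)$, and the diagram is $1/3$-balanced. By Theorem~\ref{thm:main} we may replace the squared norm by $L_{D(h_N)}$.

The convergence theorem for TASEP~\cite[Theorem 3.13]{mqr}, in the locally uniform form recalled in~\cite[Section 16.1]{dv}, says the following. If $n=n_N\to\infty$ and $n^{-1/3}(h_N(2n^{2/3}\,\cdot)-N)\to f$ in $\mathrm{UC}$, then
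\[
 n^{-1/3}\big(h_N^{2n}(0)-N+n\big)\overset{d}{\longrightarrow}\mathfrak h(1,0;f).
\]
Take $n=N+N^{1/3}s$ for fixed $s$. The hypothesis holds because $n/N\to1$. By~\eqref{eq:tasep}, $\PP(L_{D(h_N)}\le2n)$ is the probability that the left side above is at most $s(N/n)^{1/3}$. It therefore converges to $\PP(\mathfrak h(1,0;f)\le s)$ at every continuity point $s$.
\end{proof}

Let $G_\alpha^{2\to1}$ be the distribution function of the Airy$_{2\to1}$ process~\cite{bfs} at position $\alpha$. At $\alpha=0$ it is
\begin{gather*}
 G_0^{2\to1}(s)=\det(1-\mathcal A^+_{2\to1})_{L^2(s,\infty)},\\
 \mathcal A^+_{2\to1}(x,y)=\int_0^\infty\big(\mathrm{Ai}(x+u)+\mathrm{Ai}(x-u)\big)\,\mathrm{Ai}(y+u)\,du,
\end{gather*}
which is the edge law of the symplectic Schur measure in~\cite{bet}.

\begin{cor} \label{cor:examples}
Assume~\eqref{eq:moments} and~\eqref{eq:tail}, and fix $s\in\R$.
\begin{enumerate}
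\item The distance $d_N$ from $X[N,N]$ to the upper triangular matrices satisfies
\[
 \PP\big(d_N^2\le2N+(2N)^{1/3}s\big)\longrightarrow F_{\mathrm{GOE}}(s).
\]
\item For fixed $\alpha\in\R$ and $D_N=\{(i,j):i+j\le N,\ i\le N/2+\alpha N^{2/3}\}$,
\[
 \PP\Big(\|X\|_{D_N}^2\le2N+2N^{1/3}\big(s-\min(0,\alpha)^2\big)\Big)\longrightarrow G_\alpha^{2\to1}(s).
\]
\item Let $S$ be a two-sided simple random walk with $S(0)=0$, independent of $X$. Along even $N$,
\[
 \PP\big(\|X\|_{D(N+S)}^2\le2N+2N^{1/3}s\big)\longrightarrow F_0(s),
\]
where $F_0$ is the Baik--Rains distribution.
\end{enumerate}
\end{cor}

\begin{proof}
For the first part, the prescribed entries are those with $i>j$. Reversing the order of the rows turns them into the staircase $i+j\le N$. This is $D(h_N)$ for the height function with values in $\{N-1,N\}$, so $f=0$. In that case~\eqref{eq:variational} has distribution function $F_{\mathrm{GOE}}(2^{2/3}\,\cdot)$, by~\cite{joh2}; see also~\cite{qr}.

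For the second part, take the minimum of that height function and $2\lfloor N/2+\alpha N^{2/3}\rfloor-x$. The limit $f$ is $0$ on $(-\infty,\alpha]$ and $-\infty$ elsewhere. By~\cite[Theorem 1]{qr}, the supremum~\eqref{eq:variational} is then at most $s-\min(0,\alpha)^2$ with probability $G_\alpha^{2\to1}(s)$.

For the third part, the law of large numbers shows that $D(N+S)$ is $1/3$-balanced with probability tending to one. It contains the cell $(N/2,N/2)$, so $\mu(D(N+S))\ge 2N$. As Theorem~\ref{thm:main} is uniform in the diagram, we may average it over $S$. By~\eqref{eq:tasep}, the claim becomes the convergence to $F_0$ of the height at the origin in stationary TASEP of density $1/2$, proved by Ferrari--Spohn~\cite{fs}.
\end{proof}

\section{Conclusion and future outlook}
\label{sec:conclusion}

We end with three questions that our results leave open.

First, we have realized the one-point laws of the KPZ fixed point, but not its multi-point laws for general initial data. Those are last passage times across skew shapes, to which Proposition~\ref{prop:arveson} does not apply. Nor does Remark~\ref{rem:growth} extend to several times. Indeed, $L(2,2)-L(1,1)$ is independent of $L(1,1)$ and has mean $5/2$, whereas $\|Z[2,2]\|^2-|Z_{11}|^2$ tends to $|Z_{12}|^2+|Z_{21}|^2$ as $|Z_{11}|\to\infty$. Is there a natural matrix problem for skew shapes?

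Second, the proof of Theorem~\ref{thm:compare} works equally well for real entries, with a real Gaussian matrix as reference. We have no analogue of $L_D$ in that case, and no formula for the fluctuations of the distance from a real matrix to the triangular matrices.

Third, symmetric and antisymmetric matrices can be completed from shifted Young diagrams. We expect their completion norms to give half-space last passage times with general initial data, and so to extend the Pfaffian models of~\cite{br1} in the way that Theorem B extends~\eqref{eq:johansson}.

\begin{thebibliography}{99}
\small
\bibitem{avmw} M.~Adler, P.~van Moerbeke and D.~Wang. Random matrix minor processes related to percolation theory. arXiv:1301.7017.
\bibitem{arv} W.~Arveson. Interpolation problems in nest algebras. \textit{J. Funct. Anal.} 20 (1975).
\bibitem{br0} J.~Baik and E.~Rains. Limiting distributions for a polynuclear growth model with external sources. \textit{J. Stat. Phys.} 100 (2000).
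\bibitem{br1} J.~Baik and E.~Rains. Algebraic aspects of increasing subsequences. \textit{Duke Math. J.} 109 (2001).
\bibitem{bcehk} Z.~Bao, G.~Cipolloni, L.~Erd\H{o}s, J.~Henheik and O.~Kolupaiev. Decorrelation transition in the Wigner minor process. arXiv:2503.06549.
\bibitem{bar} Yu.~Baryshnikov. GUEs and queues. \textit{Probab. Theory Related Fields} 119 (2001).
\bibitem{bet} D.~Betea. Correlations for symplectic and orthogonal Schur measures. arXiv preprint, April 2018.
\bibitem{bcgr} E.~Bisi, F.~D.~Cunden, S.~Gibbons and D.~Romik. The oriented swap process and last passage percolation. arXiv:2005.02043.
\bibitem{boz} E.~Bisi, N.~O'Connell and N.~Zygouras. The geometric Burge correspondence and the partition function of polymer replicas. \textit{Selecta Math.} 27 (2021).
\bibitem{bz1} E.~Bisi and N.~Zygouras. Point-to-line polymers and orthogonal Whittaker functions. \textit{Trans. Amer. Math. Soc.} 371 (2019).
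\bibitem{bz2} E.~Bisi and N.~Zygouras. GOE and Airy$_{2\to1}$ marginal distribution via symplectic Schur functions. In \textit{Probability and Analysis in Interacting Physical Systems}, Springer, 2019.
\bibitem{bekyy} A.~Bloemendal, L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau and J.~Yin. Isotropic local laws for sample covariance and generalized Wigner matrices. \textit{Electron. J. Probab.} 19 (2014).
\bibitem{bfs} A.~Borodin, P.~Ferrari and T.~Sasamoto. Transition between Airy$_1$ and Airy$_2$ processes and TASEP fluctuations. \textit{Comm. Pure Appl. Math.} 61 (2008).
\bibitem{bp} A.~Borodin and S.~P\'ech\'e. Airy kernel with two sets of parameters in directed percolation and random matrix theory. \textit{J. Stat. Phys.} 132 (2008).
\bibitem{cha} S.~Chatterjee. A simple invariance theorem. arXiv:math/0508213.
\bibitem{cck} V.~Chernozhukov, D.~Chetverikov and K.~Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \textit{Ann. Statist.} 41 (2013).
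\bibitem{ch} I.~Corwin and A.~Hammond. Brownian Gibbs property for Airy line ensembles. \textit{Invent. Math.} 195 (2014).
\bibitem{dv} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
\bibitem{dw} A.~B.~Dieker and J.~Warren. On the largest-eigenvalue process for generalized Wishart random matrices. \textit{ALEA} 6 (2009).
\bibitem{dy} X.~Ding and F.~Yang. A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices. \textit{Ann. Appl. Probab.} 28 (2018).
\bibitem{efr} B.~Efron. Increasing properties of P\'olya frequency functions. \textit{Ann. Math. Statist.} 36 (1965).
\bibitem{eyy} L.~Erd\H{o}s, H.-T.~Yau and J.~Yin. Rigidity of eigenvalues of generalized Wigner matrices. \textit{Adv. Math.} 229 (2012).
\bibitem{ff} P.~Ferrari and R.~Frings. On the partial connection between random matrices and interacting particle systems. \textit{J. Stat. Phys.} 141 (2010).
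\bibitem{fs} P.~Ferrari and H.~Spohn. Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process. \textit{Comm. Math. Phys.} 265 (2006).
\bibitem{fw} W.~FitzGerald and J.~Warren. Point-to-line last passage percolation and the invariant measure of a system of reflecting Brownian motions. \textit{Probab. Theory Related Fields} 178 (2020).
\bibitem{fr} P.~Forrester and E.~Rains. Interpretations of some parameter dependent generalizations of classical matrix ensembles. \textit{Probab. Theory Related Fields} 131 (2005).
\bibitem{joh1} K.~Johansson. Shape fluctuations and random matrices. \textit{Comm. Math. Phys.} 209 (2000).
\bibitem{joh2} K.~Johansson. Discrete polynuclear growth and determinantal processes. \textit{Comm. Math. Phys.} 242 (2003).
\bibitem{ky} A.~Knowles and J.~Yin. Anisotropic local laws for random matrices. \textit{Probab. Theory Related Fields} 169 (2017).
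\bibitem{kra} C.~Krattenthaler. Growth diagrams, and increasing and decreasing chains in fillings of Ferrers shapes. \textit{Adv. Appl. Math.} 37 (2006).
\bibitem{ly} J.~O.~Lee and J.~Yin. A necessary and sufficient condition for edge universality of Wigner matrices. \textit{Duke Math. J.} 163 (2014).
\bibitem{mqr} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \textit{Acta Math.} 227 (2021).
\bibitem{pak} I.~Pak. Hook length formula and geometric combinatorics. \textit{S\'em. Lothar. Combin.} 46 (2001).
\bibitem{par} S.~Parrott. On a quotient norm and the Sz.-Nagy--Foia\c{s} lifting theorem. \textit{J. Funct. Anal.} 30 (1978).
\bibitem{py} N.~Pillai and J.~Yin. Universality of covariance matrices. \textit{Ann. Appl. Probab.} 24 (2014).
\bibitem{qr} J.~Quastel and D.~Remenik. Supremum of the Airy$_2$ process minus a parabola on a half line. \textit{J. Stat. Phys.} 150 (2013).
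\bibitem{sod} S.~Sodin. A limit theorem at the spectral edge for corners of time-dependent Wigner matrices. arXiv:1312.1007.
\bibitem{sos} A.~Soshnikov. A note on universality of the distribution of the largest eigenvalues in certain sample covariance matrices. \textit{J. Stat. Phys.} 108 (2002).
\bibitem{yan} X.~Yang. A law of fractional logarithm for nested complex sample covariance matrices. arXiv:2609.27804.
\end{thebibliography}

\end{document}
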